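# Local Rules for Round Crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** The *Wulff shape* of an Ising model is the equilibrium shape determined by its surface tension. At zero temperature it is known to be a polytope when the couplings are periodic, of finite range and ferromagnetic. We show that this fails completely without the sign condition, even if the two constant configurations remain the only phases. Every strictly convex norm on $\mathbb R^3$ which is computable in polynomial time is the surface tension of a nearest-neighbor Ising model on $\mathbb Z^3$ with periodic rational couplings. In particular, the Wulff shape can be an exact Euclidean ball, or have a facet which is parallel to no lattice vector.

## 1 Introduction

An interface between two phases has an energy per unit area $\tau(\nu)$ which depends on its normal $\nu$. This is the *surface tension*. Among bodies of a given volume, the surface energy is least for a dilate of the *Wulff shape* $\{x : x\cdot\nu\le\tau(\nu)\text{ for all }\nu\}$ [Wul01].

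In a lattice model at zero temperature, forces of finite range are expected to produce a polytope whose facets are lattice planes. This goes back to the counting of broken bonds by Herring [Her51] (see also [RW84]). The most general published theorem that we know is due to Chambolle and Kreutz [CK23]: the Wulff shape of a periodic *ferromagnetic* Ising model of finite range is a polytope. Their proof turns the problem into a convex one, which requires the couplings to be nonnegative. Couplings of both signs still define a surface tension when the two phases are stable [AG16, BC17]. Must the Wulff shape then be a polytope? We have not seen this stated as a formal conjecture, but it is the question left between the expectation and the theorem.

A similar expectation once existed for tilings, where all the planes known to be enforced by local rules were algebraic. Fernique and Sablik [FS19] showed that with colored tiles the only restriction is computability. Their colors run Turing machines on a digitized plane, which is allowed to fluctuate by a bounded amount.

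We apply this idea to the interface of an Ising model, and answer the above question negatively in a strong form. Any smooth, centrally symmetric convex body which can be computed efficiently is a Wulff shape (Theorem 1). A periodic model on the cubic lattice can thus have an exactly isotropic surface tension.

The interface will be a digitized plane covered with colored tiles. Each tile is first charged slightly too much. Machines drawn in the colors then add up the normal vectors of larger and larger blocks and refund the difference. The theorem of [FS19] cannot be used as it stands, because it concerns tilings without errors. Here an error costs only a bounded energy, so it must never yield more than a bounded refund, although it lies under machines of every size. Most of the work goes into this estimate.

Section 2 gives the definitions, reviews earlier results and states ours. Section 3 constructs the digitized planes and the refunds. Section 4 describes the local rules, and Section 5 turns them into a colored spin model with the desired surface tension. Section 6 reduces this model to a nearest-neighbor Ising model.

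## 2 Settings

### 2.1 Surface tension

An *Ising model* assigns a coupling $J_e$ to each nearest-neighbor edge $e$ of $\mathbb Z^3$. It is *periodic* if the couplings are invariant under $n\mathbb Z^3$ for some $n\geq1$. In a configuration $\sigma\in\{\pm1\}^{\mathbb Z^3}$, an edge is *broken* if its endpoints have different spins. The energy is the sum of $J_e$ over the broken edges.

The model satisfies the *Peierls condition* if there is $c>0$ such that every configuration with finitely many broken edges has energy at least $c$ times their number. This is the usual way to express that the two constant configurations are the only phases.

Given a unit vector $\nu$, let $Q_L$ be a cube of side $L$, centered at $0$, with two faces orthogonal to $\nu$. The *flat configuration* is $+1$ where $x\cdot\nu\ge0$ and $-1$ elsewhere. For a configuration which is flat outside $Q_L$, let $H_L$ be the energy in $Q_{L+R}$. The constant $R$ is taken large enough for every term which depends on $Q_L$ to be counted. The other terms vanish away from the plane $\nu^\perp$, so the choice of $R$ changes $H_L$ only by $O(L)$.

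The model has *surface tension* $\tau$ if, for every unit vector $\nu$,
$$\lim_{L\to\infty}L^{-2}\min H_L=\tau(\nu).$$
The same definition applies to any periodic energy of finite range whose terms vanish on two given phases.

### 2.2 Computability

A norm $\tau$ on $\mathbb R^3$ is *computable in polynomial time* if some algorithm, given $v\in\mathbb Z^3$ in binary, outputs in polynomial time an integer within $1$ of $\tau(v)$. By homogeneity, this amounts to computing $n$ digits of $\tau$ in time polynomial in $n$. The norm is *strictly convex* if its unit sphere contains no segment. Equivalently, its Wulff shape has a unique supporting plane at each boundary point. We write $|\cdot|$ for the Euclidean norm.

### 2.3 Results

Earlier work can be sorted by the sign and the periodicity of the couplings.

**Periodic ferromagnetic couplings.** Plane-like ground states were constructed in [CL05], and the surface tension was obtained by homogenization in [BP13]. For finite range, the Wulff shape is a polytope [CK23]. Other shapes can be approached by letting the period grow [BK18]. See [Bra26] for a recent overview.

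**Non-periodic media.** Isotropy can be obtained by building it into the underlying graph, as with the pinwheel tiling [RS96] or with isotropic random lattices [ACR15].

**Periodic couplings of both signs.** General representation results are given in [AG16, BC17]. The bulk ground states of such models can simulate computations [GWPN09]. This does not help here, since the Peierls condition makes the bulk trivial. We know of no earlier non-polyhedral example, and we prove:

**Theorem 1.** *Every strictly convex norm on $\mathbb R^3$ which is computable in polynomial time is the surface tension of a periodic nearest-neighbor Ising model on $\mathbb Z^3$ which has rational couplings and satisfies the Peierls condition.*

The norm $|\nu|$ gives the first corollary below. For the second, take $|\nu|+|a\times\nu|$, where $a$ is the unit vector directed by $(1,\pi,\pi^2)$. Its Wulff shape is the sum of the unit ball and of a unit disc orthogonal to $a$.

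**Corollary 2.** *The Wulff shape of such a model can be a Euclidean ball.*

**Corollary 3.** *The Wulff shape of such a model can have a facet which is parallel to no nonzero vector of $\mathbb Z^3$.*

There are only countably many such models, so Theorem 1 needs some effectivity assumption. We do not claim that polynomial time is the optimal one. Strict convexity is used only in Section 5.2. The periods that we obtain are huge, and we say nothing about positive temperature.

## 3 Balanced planes

From now on $\tau$ is as in Theorem 1. Fix $\mu>0$ and an integer $K$ such that $\mu|x|\le\tau(x)\le K|x|$. The construction depends on an integer $D\ge4$, which is chosen in Section 5.1.

### 3.1 Digitization

By thickening a digitized plane, we can make its rounding errors cancel along every row and column. The words used below come from second-order sigma-delta modulation [DD03].

**Lemma 4.** *For all real $\alpha,\beta$ there is $h:\mathbb Z^2\to\mathbb Z$ such that, for every finite horizontal or vertical segment $I\subset\mathbb Z^2$,*
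$$\Big|\sum_{u\in I}\big(h(u)-\alpha u_1-\beta u_2\big)\Big|<2.$$

*Proof.* Let $S_\gamma(t)=\lfloor\gamma t(t+1)/2\rfloor-\lfloor\gamma t(t-1)/2\rfloor$. The sum of $S_\gamma(t)-\gamma t$ over an interval telescopes to a difference of two fractional parts, so its absolute value is less than $1$. Take
$$h(u)=S_{(\alpha+\beta)/2}(u_1+u_2)+S_{(\alpha-\beta)/2}(u_1-u_2).$$
When $u$ runs through $I$, both arguments run through intervals. ∎

Let $i\in\{1,2,3\}$, and let $i'<i''$ be the other two indices. To a function $h$ we attach the vectors
$$v(u)=D^2e_i-D\big(h(u+(1,0))-h(u)\big)e_{i'}-D\big(h(u+(0,1))-h(u)\big)e_{i''},\tag{1}$$
and we write $v(B)=\sum_{u\in B}v(u)$.

Call $h$ *balanced* if it is given by Lemma 4 for slopes $D\alpha,D\beta$ with $|\alpha|,|\beta|\le1$. Its increments are then at most $D+4\le2D$ in absolute value. For a square $B\subset\mathbb Z^2$, the sum $v(B)$ telescopes to sums along four segments. Hence
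$$\big|v(B)-|B|D^2(e_i-\alpha e_{i'}-\beta e_{i''})\big|<6D,\tag{2}$$
whatever the size of $B$.

### 3.2 Rebates

Fix a function $E:\mathbb Z^3\to\mathbb Z$, computable in polynomial time, with $\tau+1\le E\le\tau+3$. Set
$$\kappa=12D,\qquad \rho=4K\kappa+11,\qquad \Theta=\rho+2K\kappa+2.$$
A *merge* is a family $v_0,\dots,v_4\in\mathbb Z^3$ such that $v_0=v_1+\dots+v_4$ and $|v_t-v_{t'}|\le\kappa$ for $1\le t,t'\le4$. Its *rebate* is
$$r=E(v_1)+\dots+E(v_4)-E(v_0).$$
By (2), if $h$ is balanced, then a square and its four quarters give a merge.

A *calibration* is a linear form $\ell$ with $|\ell|\le\tau$. It defines the *excess* $X=E-\ell\ge0$ and the *truncated excess* $Y=\min(X,\Theta)$. The next lemma shows that rebates are paid for by a bounded quantity. This is why a forged vector, however large, will yield only a bounded profit.

**Lemma 5.** *The rebate of a merge satisfies $0\le r\le\rho$ and, for every calibration,*
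$$r+Y(v_0)\le Y(v_1)+\dots+Y(v_4).$$

*Proof.* The triangle inequality gives $r\ge1$. For $t\ge1$ we have $\tau(v_t)\le\tau(v_0)/4+K\kappa$, which gives $r\le\rho$.

Since $\ell$ is linear, $r+X(v_0)=X(v_1)+\dots+X(v_4)$. This proves the claim if $X(v_1),\dots,X(v_4)\le\Theta$. Otherwise, say $X(v_1)>\Theta$. Then $Y(v_1)=\Theta\ge Y(v_0)$. Moreover $X(v_2)\ge X(v_1)-2K\kappa-2\ge\rho$, so $Y(v_2)\ge\rho\ge r$. ∎

## 4 Colored local rules

Each merge will be checked by a Turing machine. As in Robinson's construction [Rob71], a large machine uses only a sparse set of rows and columns, and smaller machines sit in the holes. This creates a danger. The outline of a machine could fail to close up and spiral into one of its own holes. A spiral has errors only at its two ends, but it could collect a rebate at each turn. We first build a device which prevents this.

### 4.1 Wheels

A *diagram* is a plane graph whose vertices lie in $\mathbb Z^2$ and whose edges are horizontal, vertical or diagonal segments, meeting only at common endpoints. Each edge carries a *signal* from a finite set. Each vertex has a type from a finite list, which prescribes the directions and signals of its edges.

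Call the points of $\mathbb Z^2$ *pixels*, and write in each pixel the half-edges which leave it. Being a diagram is then a local rule on $2\times2$ blocks of pixels. If we keep only a finite set of pixels around which this rule holds, we get a finite diagram in which some edges are cut. We end each of them with a vertex of degree one, called a *loose end*.

A *wheel diagram* has the five vertex types of a square drawn with its two diagonals. A *hub* has four diagonal edges, the *spokes*. A *south-west corner* has an edge to the north, an edge to the east and a spoke to the north-east. The other three corner types are obtained by rotation. The signal of an edge says which of the eight edges of the figure it is. For example, the east edge of a south-west corner must end at a south-east corner. A *wheel* is a component which is indeed a square with its two diagonals.

**Lemma 6.** *In a finite wheel diagram with $z$ loose ends, at most $45z$ corners do not belong to a wheel.*

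*Proof.* We may assume that the diagram is connected and is not a wheel. Let it have $n$ hubs and $q$ corners. Counting spokes gives $|q-4n|\le z$. There are $n+q+z$ vertices and $(4n+3q+z)/2$ edges, so by Euler's formula the number of faces is
$$2+n+\tfrac q2-\tfrac z2\ \ge\ 2+3n-z.$$

Consider a face without a loose end. Either all its angles are $270^\circ$, or they repeat the pattern $45^\circ,45^\circ,90^\circ$. The boundary of a face turns by $360^\circ$ in total if the face is bounded, and by $-360^\circ$ otherwise. So this face is either the unbounded one or a right isosceles triangle with its apex at a hub. The number $T$ of these triangles therefore satisfies
$$T\ge3n+1-2z.\tag{3}$$

No hub has four triangles, since the diagram is not a wheel. Call a hub *full* if it has three, and let $n'$ be the number of the other hubs. Then $T\le3n-n'$, and (3) gives $n'\le2z$.

Let $O$ be a full hub. Its four spokes have the same length. Up to a rotation, the missing triangle is the southern one. Let $c$ and $c'$ be the south-west and south-east corners of $O$. The east edge of $c$ stops before $c'$, at a loose end or at a south-east corner $c''$.

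In the second case the spoke of $c''$ cannot reach the edge $cO$, so it is shorter than $|cc''|/\sqrt2$. It stops at a loose end or at a hub $O'\ne O$. The southern face of $O'$ is not a triangle. If $O'$ were full, its spokes would have equal lengths, and its south-west corner would lie inside the edge $cc''$. This is impossible.

Each full hub thus leads to a loose end or to a corner of a non-full hub, and the path can be traced back uniquely. Hence $n-n'\le z+4n'$. So $n\le11z$ and $q\le45z$. ∎

### 4.2 Boards

A *grid diagram* has only horizontal and vertical edges. Its vertices are called *cells*. A cell has an edge in each of the four directions, except that it may lack one direction, or two perpendicular ones. The signal of an edge records which direction perpendicular to it, if any, is lacking at its endpoints. For example, a cell with no west edge is joined vertically only to cells with no west edge.

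The edges along which a direction is lacking form the *rim*. A cell which lacks the west and south directions is an *origin*. A *board* is a component of a finite grid diagram which has no loose end.

**Lemma 7.** *A closed curve of the rim is a rectangle which encloses its whole component. A component has at most one such curve. A board is a full rectangular array of cells.*

*Proof.* Follow the curve with the lacking direction on the left. It is simple and turns only to the right, so it is a rectangle. No edge leaves it outwards, so it encloses its component. Two such rectangles in one component enclose each other, hence coincide.

In a board, a topmost cell lies on the rim, and every curve of the rim is closed. So the rim is a single rectangle. Every edge extends in both directions until it reaches this rectangle. Since edges do not cross, each of the resulting rows meets each of the columns at a cell. ∎

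The cells of a board thus behave as Wang tiles in a rectangle. We use further signals to impose the following.

**(B1)** Each column carries five letters from $\{0,1,\square\}$, on *tracks* numbered $0$ to $4$. Deleting the letters $\square$ from track $t$ gives a word $w_t$. We fix a binary encoding of $\mathbb Z^3$ by nonempty words.

**(B2)** Each board is a *source* or an *adder*. Every origin carries a *rebate* $r\in\{0,\dots,\rho\}$, which is $0$ for a source. The rows of an adder, read upwards, are the successive configurations of a Turing machine whose tape is formed by the columns, as in [Ber66]. The top row must be accepting. The machine accepts only if $w_0,\dots,w_4$ encode a merge with rebate $r$. Once it has accepted, it stays idle.

**(B3)** A source has one *thread*, numbered $0$. An adder has five, numbered $0$ to $4$. A thread starts at the origin, runs north along the rim, turns east into one row and follows it to its end. It never branches, and only an origin can start it. In its row, thread $t$ passes once through three phases: before, in and after its *port*. The port is a nonempty segment whose ends are cells, and track $t$ is $\square$ outside the columns of the port. Port $0$ is the *output* and the other ports are the *inputs*.

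To accept a merge, the machine needs a number of columns which is polynomial in $\log D$ and in the length of the words. It needs a number of rows which is polynomial in the number of columns. These two polynomials do not depend on $D$.

### 4.3 Tiles

We superimpose eight *layers*, indexed by $\mathbb Z/8\mathbb Z$. Each layer consists of a wheel diagram and a grid diagram. Distinct diagrams may cross each other.

Let $P\geq64$ be a power of two, to be chosen in Section 4.4. A *color* is a $P\times P$ array of pixels. A *tile* is a color together with a vector $v\in\mathbb Z^3$. The *rebate of a tile* is the sum of the rebates of its origins, so it is at most $8P^2\rho$. Besides the above rules, we require the following.

**(R1)** In each layer, a pixel lies on a west side in the wheel diagram if and only if it lies on the rim of the grid diagram, with the west direction lacking. The same holds for the other three directions. In particular, the origins are the south-west corners.

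**(R2)** The inputs of a layer are pairwise disjoint. Each input of layer $a$ coincides with an output of layer $a-1$. At every pixel of this segment, the two ports show the same letter of their respective tracks. A pixel which is not a cell shows $\square$.

**(R3)** A tile contains the origin of at most one source. If it contains one, this source is a board lying inside the tile, and its word $w_0$ encodes the vector of the tile.

Rule (R2) is local, because a pixel records whether it is the first, the last or an inner pixel of a port. An output need not be matched with an input.

We now show that the rebates never exceed the excess, up to a bounded amount per error.

**Proposition 8.** *Let $\Omega\subset\mathbb Z^2$ be finite, and let $\partial\Omega$ be the set of points outside $\Omega$ which are adjacent to it, diagonally or not. Put tiles on $\Omega\cup\partial\Omega$. Assume that each tile of $\Omega$ satisfies (R3), and that the other rules hold in the $3\times3$ patch around it. Then, for every calibration,*
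$$\sum_{u\in\Omega}r(u)\le\sum_{u\in\Omega}X(v(u))+2^{14}P^2\Theta\,|\partial\Omega|,$$
*where $r(u)$ and $v(u)$ are the rebate and the vector of the tile at $u$.*

*Proof.* Restrict the sixteen diagrams to the pixels of $\Omega$. They have in total $z\le2^7P^2|\partial\Omega|$ loose ends.

By (R1) and Lemma 6, at most $45z$ origins do not lie on a wheel. An origin on a wheel lies on a closed curve of the rim. By Lemma 7, distinct origins of this kind lie in distinct components, and at most $z$ of these components are not boards. So at most $46z$ origins lie outside boards.

Take an output which lies outside boards and follow its thread backwards. We reach a loose end or an origin outside boards. Distinct outputs lead to distinct ends, by (B3). So at most $47z$ outputs lie outside boards.

Now sum the inequality of Lemma 5 over the boards which are adders. By (R2), their inputs are matched injectively with outputs. If the matched output belongs to a board, then the two words are equal. Otherwise we bound the term $Y(v_t)$ by $\Theta$.

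Each term which comes from the output of an adder is cancelled by the term $Y(v_0)$ of this adder. By (R3), the terms which come from sources add up to at most $\sum_\Omega X(v(u))$. The adder boards therefore have total rebate at most $\sum_\Omega X(v(u))+47z\Theta$. The remaining origins contribute at most $46z\rho$. Since $\rho\le\Theta$ and $93\le2^7$, the result follows. ∎

### 4.4 Layout

Conversely, all the rebates can be collected on a balanced plane.

**Proposition 9.** *One can choose $P\le(\log D)^{O(1)}$ with the following property. For every balanced $h$ and every $n\ge0$, the vectors (1) can be given colors which satisfy all the rules, in such a way that*
$$\sum_{u\in B}\big(E(v(u))-r(u)\big)=E(v(B))$$
*for every square $B=2^ny+[0,2^n)^2$ with $y\in\mathbb Z^2$.*

*Proof.* Let $L_k=2^kP$. A *block of level $k$* is a square of pixels $L_ky+[0,L_k)^2$. The blocks of level $0$ are the tiles, and a block of level $k\ge1$ has four *children*. Write $j\prec k$ if $0\le j<k$ and $j\equiv k \pmod 8$. Set
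$$o_k=\tfrac12\sum_{j\prec k}L_j<L_k/500.$$

*Wheels.* In each block of level $k$, draw a wheel in layer $k\bmod 8$. Its hub is the center of the block shifted by $(o_k,0)$, and its half-side is $3L_k/16+o_k/2$.

Let $j\prec k$ and work modulo $L_j$. The points $(x,y)$ of the filled squares of level $j$ satisfy
$$x,y\in(0.3L_j,\,0.7L_j),\qquad x\pm y\in(-0.4L_j,\,0.4L_j).$$
On the other hand, $o_k\equiv L_j/2+o_j$ and $o_k/2\equiv L_j/4+o_j/2$. So for a wheel of level $k$:

- the spokes lie on lines $x\pm y\equiv L_j/2+o_j$;
- the horizontal sides lie on lines $y\equiv\pm(L_j/4+o_j/2)$;
- the vertical sides lie on lines $x\equiv L_j/4+o_j/2$ and $x\equiv 3L_j/4+3o_j/2$.

All these lines miss the squares of level $j$. The wheels of a layer are thus disjoint.

*Free lines.* Let $F_k$ be the set of integers $x$ such that $x\bmod L_j<L_j/4$ for all $j\prec k$. A row or column with its coordinate in $F_k$ also misses the squares of the levels $j\prec k$. The board of a block of level $k$ will have the square of its wheel as rim, and its other rows and columns will be taken in $F_k$. The boards of a layer are then disjoint.

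For $k\ge1$, measure coordinates from the corner of a block and consider
$$I^-=\big[\tfrac{21}{64}L_k,\tfrac{22}{64}L_k\big),\qquad I^+=\big[\tfrac{43}{64}L_k,\tfrac{44}{64}L_k\big).$$
Each of the four sets $I^\pm\times I^\pm$ lies inside the square of the block and inside the square of one of its children. Membership in $F_k\cap F_{k-1}$ only requires at most $3k/8$ binary digits to vanish, all of weight less than $L_k/64$. So each of $I^-$ and $I^+$ contains at least $2^{k/2}P/64$ elements of $F_k\cap F_{k-1}$.

*Boards.* The vector $v(B)$ of a block $B$ of level $k$ is encoded by $O(k+\log D)$ letters. For each child, choose in the corresponding set $I^\pm\times I^\pm$ one row, and one column per letter of its word, all in $F_k\cap F_{k-1}$. Include these lines in both boards. Write the word in these columns, on track $0$ of the child and on one of the tracks $1,\dots,4$ of the parent. Put the two ports on the chosen row, between the first and the last chosen column.

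Boards of level $0$ are sources and the others are adders. To each adder, add further columns and then rows from $I^-\cap F_k$, until its machine has enough space and time. The number of lines needed is polynomial in $k+\log D$. For a suitable $P\le(\log D)^{O(1)}$, it is at most $2^{k/2}P/64$ for every $k$.

By (2), each adder receives a merge. We write the rebate of this merge at its origin, which Lemma 5 allows. Finally, erase the levels above $n$. All the rules hold, and the rebates in a block of level $n$ telescope to the claimed identity. ∎

## 5 A colored spin model

### 5.1 Plates

By strict convexity and compactness, there is $\delta\in(0,1)$ with the following property. If a calibration satisfies $\ell\ge(1-\delta)\tau$ at two nonzero vectors $N$ and $N'$, then
$$\big|\,N/|N|-N'/|N'|\,\big|<\tfrac13.\tag{4}$$
Set $\Gamma=2^{18}P^2\Theta$. Since $\Theta=O(D)$ and $P\le(\log D)^{O(1)}$, we can fix $D$ so that
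$$\delta\mu D^2\ge11\,\Gamma.\tag{5}$$
Set $\Lambda=K+2\Gamma$.

For a *direction* $i\in\{1,2,3\}$ and $u\in\mathbb Z^2$, the *pillar* $(i,u)$ is the set of sites $x$ with $(x_{i'},x_{i''})\in Du+[0,D)^2$. A *slot* is a pillar together with a height $h\in\mathbb Z$. It stands for the $D^2$ edges of this pillar which join the heights $x_i=h$ and $x_i=h+1$.

A configuration gives a spin to each site, and either a color or a blank to each slot. The two phases have constant spins and blank slots. The *normal* $n_e$ of a broken edge is the unit vector along it which points to the spin $+1$.

A colored slot is a *plate of sign $s$* if, in its pillar, the spins equal $s$ at the heights $h+1,\dots,h+5D$ and equal $-s$ at the heights $h-5D+1,\dots,h$. Two plates are *neighbors* if they have the same direction and sign, lie in adjacent pillars, and their heights differ by at most $2D$. The plates of a pillar are at least $5D$ apart, so a plate has at most one neighbor on each side.

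Suppose that a plate $p$ has neighbors in the pillars $u+(1,0)$ and $u+(0,1)$. It then *claims* its own $D^2$ edges and the two walls of broken edges which join it to these neighbors. These are at most $5D^2$ edges. Their normals add up to $N(p)=s\,v(p)$, where $v(p)$ is given by (1). We have $D^2\le|N(p)|\le3D^2$. The color of $p$ and the vector $v(p)$ form a tile, whose rebate is denoted by $r(p)$.

A plate is *good* if the following conditions hold:

- it is the center of a $3\times3$ patch of plates in which adjacent plates are neighbors;
- it satisfies (R3), and the colors of this patch satisfy the other rules;
- no edge that it claims is claimed by another plate.

The energy is the sum of three kinds of terms:

- $E(v(p))-r(p)$ for each good plate $p$;
- $\Lambda$ for each colored slot which is not a good plate;
- $\Lambda$ for each broken edge which is not claimed by a good plate.

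This energy has finite range and integer values. It is invariant under $D\mathbb Z^3$ and under the flip of all the spins. Each of its terms is at least $1$, because $r(p)\le8P^2\rho\le\mu D^2$ by (5). Every broken edge and every colored slot lies within a bounded distance of such a term.

### 5.2 Lower bound

**Proposition 10.** *Every configuration which is flat outside $Q_L$ satisfies $H_L\ge L^2\tau(\nu)-O(L)$.*

*Proof.* Choose a calibration with $\ell(\nu)=\tau(\nu)$. We consider only the edges in $Q_{L+R}$, where $R$ is large enough for this cube to contain all the slots which are colored and all the edges which are claimed. The sum of the normals $n_e$ telescopes along lattice lines. It is thus the same as for the flat configuration, namely $L^2\nu+O(L)$. So it suffices to prove that
$$H_L\ge\sum_{e\text{ broken}}\ell(n_e).\tag{6}$$

Call a good plate *cheap* if $\ell(N(p))\ge(1-\delta)\tau(N(p))$, and *expensive* otherwise. Call a cheap plate *single* if it is the only cheap plate of its pillar. Let

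- $a$ be the number of colored slots which are not good plates,
- $b$ be the number of expensive plates,
- $c$ be the number of cheap plates which are not single,
- $f$ be the number of broken edges which are not claimed by a good plate.

*Few plates are stacked.* Suppose that there is a cheap plate of direction $i$, and let $s_i$ be its sign. The $i$-th entry of $s_iN/|N|$ is at least $1/3$ for this plate. By (4), it is positive for every cheap plate. Hence all the cheap plates of direction $i$ have sign $s_i$. Moreover, the edges parallel to $e_i$ which a given plate claims all have the same normal. So no cheap plate claims an edge with normal $-s_ie_i$.

Between two consecutive cheap plates of a pillar of direction $i$, there are at least $D^2$ broken edges with normal $-s_ie_i$, one on each line. A pillar with $m\ge2$ cheap plates thus contains at least $mD^2/2$ of them. Summing over the pillars of the three directions gives $cD^2/2\le f+5D^2b$. The number $U$ of colored slots which are not single plates therefore satisfies
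$$U=a+b+c\le a+11b+2f.\tag{7}$$

*Rebates.* Call a single plate *sound* if the nine plates of its patch are single. A slot lies in the patches of at most eight other plates. So at most $8U$ single plates are not sound.

Fix a direction $i$, and place each single plate of this direction at the point $u\in\mathbb Z^2$ of its pillar. No point is used twice. The tiles placed around a sound plate are exactly those of its patch. So Proposition 8 applies to the set of sound plates, with the calibration $s_i\ell$. The three resulting boundaries have at most $8U$ points in total.

Write $X(p)=E(v(p))-\ell(N(p))$, which is nonnegative because $\tau$ is even. At most $9U$ good plates are not sound, and each has rebate at most $8P^2\rho$. We obtain
$$\sum_{p\text{ good}}r(p)\le\sum_{p\text{ sound}}X(p)+\Gamma U.\tag{8}$$

*Conclusion.* An expensive plate satisfies $X(p)\ge\delta\mu D^2$, and a broken edge satisfies $\ell(n_e)\le K$. Good plates claim disjoint sets of edges. So, by (7) and (8),
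$$\begin{aligned}H_L-\sum_e\ell(n_e)&\ge\sum_{p\text{ good}}\big(X(p)-r(p)\big)+\Lambda a+(\Lambda-K)f\\&\ge\delta\mu D^2b+\Lambda a+(\Lambda-K)f-\Gamma(a+11b+2f).\end{aligned}$$
This is nonnegative by (5) and the choice of $\Lambda$, which proves (6). ∎

### 5.3 Upper bound

**Proposition 11.** *The colored model has surface tension $\tau$.*

*Proof.* Choose $i$ such that $|\nu_i|$ is maximal, and write $\nu=\nu_i(e_i-\alpha e_{i'}-\beta e_{i''})$. Let $h$ be balanced for these $\alpha$ and $\beta$. In the pillar $(i,u)$, put the spin $\operatorname{sign}\nu_i$ above the height $h(u)$ and the opposite spin elsewhere. This interface stays at a bounded distance from $\nu^\perp$.

Fix $n$, and color the slots at the heights $h(u)$ as in Proposition 9. They are all good plates, and they claim all the broken edges. By (2), a square $B$ of $4^n$ plates as in that proposition has energy
$$E(v(B))\le4^nD^2\,\tau(\nu)/|\nu_i|+6KD+3.$$
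It covers an area $4^nD^2/|\nu_i|$ of the plane $\nu^\perp$.

Replacing the configuration by the flat one outside $Q_L$ changes $H_L$ by $O(L)$. For fixed $n$, the squares cut by the boundary also contribute $O(L)$. Hence
$$\limsup_{L\to\infty}L^{-2}\min H_L\le\tau(\nu)+\frac{6KD+3}{4^nD^2}.$$
Let $n\to\infty$ and use Proposition 10. ∎

## 6 Removing colors

It remains to express the colored model through nearest-neighbor couplings. The devices used here are classical: auxiliary spins for many-body terms [FD05], and chains of strong bonds for distant pairs [Bar82] (see also [DC16]). We check that they preserve the phases and the surface tension.

*Proof of Theorem 1.* We proceed in three steps, each performed periodically. A *box* is a cube $Dy+[0,D)^3$ with $y\in\mathbb Z^3$.

*Spins only.* By adding colors which violate the rules, we may assume that the number of states of a slot is a power of two. Encode this state by extra spins, read relatively to a reference spin of its box. A blank is encoded by spins which all equal the reference.

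Group the terms of the energy by box. Each box gets a function of finitely many spins $s_0,\dots,s_m$. This function has nonnegative integer values, is invariant under the global flip, and vanishes when the spins are equal. We can write it as $g(t)$, where $t=(s_0s_1,\dots,s_0s_m)$ and $g(\mathbf 1)=0$ for $\mathbf 1=(1,\dots,1)$.

*Pairs only.* For each box and each $w\in\{\pm1\}^m$, add an auxiliary spin $y_w$. Set $a_{\mathbf 1}=(1+s_0y_{\mathbf 1})/2$, and $a_w=(1-s_0y_w)/2$ for $w\ne\mathbf 1$. Let $A>\max g$ be an integer, and let $d$ be the Hamming distance. Replace $g$ by
$$\Psi=A+\sum_w\big(A-g(w)\big)\,a_w\,\big(2d(t,w)-1\big).$$
The minimum of $\Psi$ over the auxiliary spins is $g(t)$. It is attained only when $a_t=1$ and the other $a_w$ vanish. Any other choice costs at least $1$ more.

Since $d(t,w)$ is affine in $t$ and $s_0^2=1$, the function $\Psi$ is a constant plus a rational combination of products of two spins. It vanishes when all the spins are equal. So it is a sum of rational couplings over the pairs of spins which differ. We now have a pair model on a periodic graph of finite range.

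*Nearest neighbors only.* Draw this graph periodically in $\mathbb R^3$, with a short axis-parallel segment for each vertex and a rectilinear path for each edge. In dimension three, general position lets us avoid all crossings and use only rational coordinates. After a dilation by a suitable integer $\lambda$, the drawing lies in the lattice graph $\mathbb Z^3$.

Designate one lattice edge on each path. Removing the designated edges leaves one finite connected *cluster* for each vertex. Attach the remaining sites to adjacent clusters, one orbit at a time. The clusters then form a periodic partition of $\mathbb Z^3$ into finite connected sets.

Give each designated edge the coupling of its pair. Give each edge inside a cluster a rational coupling $J^*$, and give all the other edges the coupling $0$. We choose $J^*$ to exceed by at least $1$ the sum of the absolute values of the designated couplings at any cluster. Fix a root in each cluster, periodically. Aligning a non-uniform cluster with its root lowers the energy by at least $1$.

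*Energies.* An Ising configuration is decoded into a colored one by reading the roots and forgetting the auxiliary spins. Its energy is at least the colored energy, plus the number of non-uniform clusters, plus the number of boxes whose auxiliary spins are not optimal. Conversely, every colored configuration has an encoding with the same energy.

If none of these contributions occurs within a large fixed distance of an edge, then the spins around this edge encode one of the two phases, and the edge is not broken. This gives the Peierls condition.

Encoding and decoding are local maps which preserve the two phases. They therefore respect the flat boundary condition, up to changing the side of the cube by $O(1)$ and changing spins at a bounded distance from $\nu^\perp$ outside the cube. These last changes affect $H_L$ by $O(L)$. So, for some constant $C$, the least Ising energy for $Q_{\lambda L}$ lies between the least colored energies for $Q_{L+C}$ and $Q_{L-C}$, up to $O(L)$.

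By Proposition 11, the Ising model has surface tension $\lambda^{-2}\tau$. Multiplying all the couplings by $\lambda^2$ completes the proof. ∎
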